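\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\epf}{\ensuremath{\diamondsuit}}
\newcommand{\oc}{\ensuremath{\mathcal{O}}}
\newcommand{\wc}{\ensuremath{\mathcal{W}}}
\newcommand{\PN}{\mathbf{P}^N}
\newcommand{\Pn}{\mathbf{P}^n}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{On branched coverings of subvarieties of small codimension.}
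\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Hartshorne's conjecture (\cite{Ha}) predicts that a smooth subvariety of $\PN(\C)$ of small codimension is a complete intersection. It was suggested by Barth's theorem (\cite{Ba}). Lazarsfeld (\cite{L1}) discovered that Barth's theorem has a counterpart for branched coverings, where the degree plays the role of the codimension: if $f:X\to\Pn$ is a covering of degree $d$, with $X$ smooth, then $H^i(\Pn,\C)\simeq H^i(X,\C)$ for $i\leq n+1-d$. The counterpart of the conjecture is the following problem: if the dimension is large with respect to $d$, is $X$ a complete intersection in the total space of a sum of line bundles on the base? The problem makes sense over any base $Y$ to which Barth's theorem applies. When $Y\subset\PN$ is a hypersurface it asks for a Lefschetz theorem, since a positive answer implies that every covering of $Y$ of low degree comes from a covering of $\PN$.
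\par
The answer is classical for double coverings, and it is positive for triple co\-ve\-rings of $\Pn$, $n\geq 4$ (\cite{L1}, \cite{Fj}). If $f:X\to\Pn$ is a linear projection, the question is whether a variety of low degree is a complete intersection; this was proved in \cite{Ha}, \cite{BV}, and the optimal bound has just been obtained by Fedorov (\cite{Fe}). However, projections of given degree and dimension form a bounded family, whereas the branch divisor of a covering of degree $d$ can have arbitrarily large degree. Over other bases the work has centred on a weaker property, the ampleness of the Tschirnhausen bundle $(f_*\oc_X/\oc_Y)^*$, for homogeneous or Fano varieties (e.g. \cite{KM}, \cite{PS}, \cite{De}). For a hypersurface of high degree, even this property and the analogue of Lazarsfeld's theorem don't seem to be known.
\par
We prove the following (see Theorem \ref{thm}, Theorem \ref{thm2}, Cor. \ref{lef}):

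\begin{theorem}
Let $Y\subset\PN$ be a smooth subvariety of dimension $n$ and let $f:X\to Y$ be a finite surjective morphism of degree $d\geq 2$, with $X$ smooth and irreducible. Assume
$$2n-N\geq 2(d-1)\lfloor\log_2d\rfloor+2.$$
Then $f_*\oc_X/\oc_Y$ is a successive extension of line bundles $\oc_Y(-w)$, $w>0$.
\par
If $Y$ is a complete intersection, then $X$ is a weighted complete intersection, $f$ extends to a finite flat covering of $\PN$, and $H^i(Y,\Z)\simeq H^i(X,\Z)$ for $i<n$.
\end{theorem}

The bound involves neither the degree of $Y$ nor that of the branch divisor, and it is optimal up to a factor of order $\log d$ (Example \ref{ex}). On the way we get a splitting criterion for vector bundles (Prop. \ref{flag}) and a characterization of complete intersections of codimension two (Cor. \ref{cod2}).
\par
The proof looks at the locus where $f$ is most singular. The fibres of $f$ are Artinian complete intersections, and the most special one, $A$, occurs along a closed subvariety $Z\subset Y$ whose codimension is bounded in terms of $d$. Now the identity component of $\Aut(A)$ is solvable (\cite{KP}, \cite{Sc}, \cite{Pe}), and this provides $f_*\oc_X$ with a complete flag of subbundles over $Z$. We know nothing about the singularities of $Z$, and $Y$ has in general no automorphisms with which to move it. But the translates of $Z$ in $\PN$ still meet $Y$, and this is enough to bound the instability of $f_*\oc_X$. Bogomolov's inequality gives the opposite bound, so a flag exists over all of $Y$. Finally we show that $A$ is graded, and its equations lift to equations of $X$. The study of the highest ramification loci of a covering goes back to \cite{GL}.

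\section{Generalities.}

\emph{Notations.}
\par
We work over $\C$; a variety is reduced and irreducible. We denote by $H$ the hyperplane class and by $\equiv$ numerical equivalence. A \emph{flag} in a vector bundle $E$ is a filtration by subbundles whose successive quotients are line bundles.
\bigskip

We will use the following known results:
\begin{itemize}
\item[(A)] (\cite{Ba}, \cite{Lar}) If $Y\subset\PN$ is a smooth subvariety of dimension $n$ with $2n-N\geq 4$, then $Y$ is simply connected (hence $H^1(\oc_Y)=0$), $\Pic(Y)=\Z.H$ and $H^4(Y,\Q)=\Q.H^2$.
\item[(B)] (\cite{FH}) If $Z\subset\PN$ is any closed subvariety with $2\dim(Z)>N$, every finite \'etale covering of $Z$ is trivial.
\item[(C)] (Hodge index theorem, \cite{K2}, Thm. 9.6.3) If $L$ is a line bundle on a projective variety of dimension $m\geq 2$ and $L.H^{m-1}=L^2.H^{m-2}=0$, then $L\equiv 0$.
\item[(D)] (Bogomolov's inequality and its equality case, \cite{BS}) Let $G$ be a slope stable reflexive sheaf of rank $r$ on a smooth projective $n$-fold and set $\Delta(G)=c_1(G)^2-2r\ch_2(G)$. Then $\Delta(G).H^{n-2}\geq 0$, and if equality holds, $G$ is locally free and projectively flat.
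\item[(E)] (\cite{Mu}) If $L$ is an ample line bundle on a normal projective variety of dimension at least two, then $H^1(L^{-1})=0$.
\end{itemize}

The first lemma is a numerical form of Barth's theorem which allows arbitrary singularities. As in Hartshorne's proof of Barth's theorem (\cite{Ha}), it comes from a self-intersection formula.

\begin{lemma}
\label{pic}
Let $Z\subset\PN$ be a closed subvariety of dimension $m$, with $2m\geq N+2$. For every line bundle $L$ on $Z$ there exists $a\in\Q$ such that $L\equiv aH$.
\end{lemma}

\textbf{Proof.}
Replacing $L$ by a twist of one of its powers, we may assume $L.H^{m-1}=0$. We use the indices $1,2$ for pull-backs by the projections of $Z\times Z$.
\par
The diagonal of $\PN\times\PN$ is the zero scheme of a section of $\oc(1)\boxtimes T_{\PN}(-1)$, and the top Chern class of this bundle is $\delta=\sum_{i+j=N}H_1^iH_2^j$. Restricting the section to $Z\times Z$ we see, by \cite{Fu}, Prop. 14.1, that $\delta\cap[Z\times Z]$ is represented by a cycle supported on the diagonal of $Z\times Z$. Since $L_1\otimes L_2^{-1}$ is trivial on this diagonal, we have on $Z\times Z$:
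$$
(L_1-L_2).L_1.H_1^{2m-N-2}.\delta=0.
$$
In the term containing $L_1^2$ only the summand $j=m$ of $\delta$ contributes, and in the term containing $L_1L_2$ only $j=m-1$. So the equality reads $(L^2.H^{m-2})(H^m)-(L.H^{m-1})^2=0$. Hence $L^2.H^{m-2}=0$ and we conclude with (C). \epf
\bigskip

The second lemma will replace homogeneity.

\begin{lemma}
\label{move}
Let $Z\subset Y\subset\PN$ be closed subvarieties, of dimensions $m$ and $n$, with $m+n>N$. Let $\wc$ be a vector bundle on $Y$. If $\wc_{|Z}$ is ample, then $H^0(Y,\wc^*)=0$.
\end{lemma}

\textbf{Proof.}
Set $G=PGL_{N+1}$ and $\mathcal{Z}=\{(g,y)\in G\times Y\mid y\in gZ\}$. The projection $\mathcal{Z}\to G$ is projective, its fibre over $g$ is $gZ\cap Y$ and its fibre over the identity is $Z$. Ampleness on fibres is an open condition, without any flatness assumption (apply \cite{L2}, Thm. 1.2.17, to the tautological line bundle of $\wc$). Hence $\wc$ is ample on $gZ\cap Y$ for general $g$.
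\par
Let $\sigma$ be a non-zero section of $\wc^*$, with zero locus $Y_0\neq Y$. The intersection $gZ\cap Y$ is non-empty and all its components have dimension at least $m+n-N\geq 1$. By \cite{K1}, for general $g$ we have $\dim(gZ\cap Y_0)<m+n-N$. So there is an integral curve $C\subset gZ\cap Y$ not contained in $Y_0$. On the normalization of $C$, the image of $\sigma:\wc\to\oc$ is a line bundle of degree $\leq 0$ which is a quotient of an ample bundle. This is impossible. \epf

\section{Vector bundles with a flag on a large subvariety.}

Elencwajg and Forster (\cite{EF}) recognize split bundles on $\Pn$ by comparing $c_2$ with the splitting type on a line. The next proposition rests on a comparison of the same kind.

\begin{proposition}
\label{flag}
Let $Y\subset\PN$ be a smooth subvariety of dimension $n$, with $2n-N\geq 4$, and let $E$ be a vector bundle of rank $d$ on $Y$. Assume there exists a closed subvariety $Z\subset Y$, with $2\dim(Z)\geq N+2$, such that $E_{|Z}$ has a flag. Then $E$ has a flag $0=E_0\subset E_1\subset\dots\subset E_d=E$ with
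$$
E_i/E_{i-1}\simeq\oc_Y(a_i),\qquad a_1\geq\dots\geq a_d.
$$
In particular, if $H^1(\oc_Y(k))=0$ for every $k$, then $E$ splits.
\end{proposition}

\textbf{Proof.}
Set $m=\dim(Z)$. By Lemma \ref{pic}, the quotients of the flag of $E_{|Z}$ are, in some order, numerically equivalent to $a_1H,\dots,a_dH$, where $a_1\geq\dots\geq a_d$ are rational numbers. By (A), $c_1(E)$ and $\ch_2(E)$ are multiples of $H$ and $H^2$. The coefficients can be computed on $Z$, so:
\begin{equation}
c_1(E)=\Big(\sum a_i\Big)H,\qquad 2\ch_2(E)=\Big(\sum a_i^2\Big)H^2. \label{eq:ch}
\end{equation}
$\underline{Claim:}$ If $E'\subset E$ is a subsheaf of rank $r>0$ with $c_1(E')=kH$, then $k\leq a_1+\dots+a_r$.
\par\noindent
Indeed $E'$ gives a non-zero section of $(\wedge^rE)(-k)$. The restriction to $Z$ of the dual bundle has a flag whose quotients are numerically equivalent to $(k-a_{i_1}-\dots-a_{i_r})H$, $i_1<\dots<i_r$. If $k>a_1+\dots+a_r$, this restriction is an extension of ample line bundles, hence ample. Since $m+n>N$, this contradicts Lemma \ref{move}.
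\par
Refine the Harder-Narasimhan filtration of $E$ to a filtration $0=E_0\subset\dots\subset E_t=E$ whose quotients $G_j=E_j/E_{j-1}$ are torsion free and slope stable. Let $r_j$ be the rank of $G_j$ and write $c_1(G_j)=r_j\mu_jH$, so that $\mu_1\geq\dots\geq\mu_t$. Let $b_1\geq\dots\geq b_d$ be the sequence in which $\mu_j$ is repeated $r_j$ times, and set $s_r=\sum_{i\leq r}(a_i-b_i)$. By (\ref{eq:ch}), $s_d=0$. If $b_r>b_{r+1}$, then $r$ is the rank of some $E_j$, so $s_r\geq 0$ by the claim. Summing by parts:
$$
\sum b_i(a_i-b_i)=\sum_{r<d}(b_r-b_{r+1})s_r\geq 0.
$$
It follows that
\begin{equation}
\sum a_i^2-\sum b_i^2\geq\sum(a_i-b_i)^2. \label{eq:up}
\end{equation}
On the other hand $2\ch_2(G_j)=r_j\mu_j^2H^2-\Delta(G_j)/r_j$. Adding these equalities and using (\ref{eq:ch}):
\begin{equation}
\Big(\sum a_i^2-\sum b_i^2\Big)H^n=-\sum_j\frac{1}{r_j}\Delta(G_j).H^{n-2}. \label{eq:down}
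\end{equation}
The difference $\Delta(G_j)-\Delta(G_j^{**})$ is $2r_j$ times the effective codimension two cycle of $G_j^{**}/G_j$. So, by (D):
$$
\Delta(G_j).H^{n-2}\geq\Delta(G_j^{**}).H^{n-2}\geq 0.
$$
Comparing (\ref{eq:up}) and (\ref{eq:down}), we see that $a_i=b_i$ for every $i$ and that both inequalities above are equalities. Hence $G_j^{**}/G_j$ is supported in codimension at least three, and $G_j^{**}$ is a projectively flat bundle. Since $Y$ is simply connected, $G_j^{**}$ is a sum of copies of a line bundle. Being stable, it has rank one. So $t=d$ and $G_j^{**}\simeq\oc_Y(a_j)$.
\par
It remains to see that $G_j=G_j^{**}$. This holds on an open set $Y'$ whose complement has codimension at least three. Assume by induction that $E_{j-1}$ is locally free. Then $H^1(Y,E_{j-1}(-a_j))\simeq H^1(Y',E_{j-1}(-a_j))$, so the extension $E_{j|Y'}$ is the restriction of an extension on $Y$:
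$$
0\to E_{j-1}\to E'_j\to\oc_Y(a_j)\to 0.
$$
The sheaf $E_j$ is saturated in $E$, hence reflexive, so its isomorphism with $E'_j$ over $Y'$ extends to $Y$. Thus $E_j$ is locally free and $G_j\simeq\oc_Y(a_j)$. \epf
\bigskip

Before turning to coverings, we note what this gives in codimension two:

\begin{corollary}
\label{cod2}
Let $X\subset\PN$, $N\geq 6$, be a smooth subvariety of codimension two. If the normal bundle of $X$ has a line subbundle over some closed subvariety $Z\subset X$ with $2\dim(Z)\geq N+2$, then $X$ is a complete intersection.
\end{corollary}

\textbf{Proof.}
Since $N\geq 6$, $X$ is the zero scheme of a section of a rank two bundle $E$ on $\PN$ (see \cite{Ha}), and $E_{|X}$ is its normal bundle. By Prop. \ref{flag}, applied with $Y=\PN$, $E$ splits. \epf

\section{Coverings of low degree.}

\subsection{Preliminaries}

\begin{notations}
\label{not}
From now on $Y\subset\PN$ is a smooth subvariety of dimension $n$ and $f:X\to Y$ is a finite flat morphism of degree $d\geq 2$, where $X$ is a connected, reduced, locally complete intersection scheme. (If $X$ is a smooth variety, every finite surjective morphism $X\to Y$ is flat.) We set
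$$
E=f_*\oc_X,\qquad \tau=(d-1)\lfloor\log_2d\rfloor,
$$
and we assume $2n-N\geq 2\tau+2$. In particular (A) applies to $Y$.
\par
For $y\in Y$, the fibre $E(y)$ is the algebra of the scheme $f^{-1}(y)$. This scheme is cut out on $X$ by a regular sequence, so $E(y)$ is an Artinian complete intersection: each of its local factors has the form $\C[[y_1,\dots,y_e]]/(g_1,\dots,g_e)$.
\end{notations}

There are three steps. We will show that:
\begin{itemize}
\item the automorphism group of a fibre has solvable identity component, of dimension at most $\tau$,
\item the most special fibre occurs in codimension at most $\tau$,
\item the most special fibre is graded.
\end{itemize}

\subsection{The automorphism group of a fibre has solvable identity component.}

The second part of the next lemma is due to Kraft and Procesi in the graded case (\cite{KP}) and to Schulze and Perepechko in general (\cite{Sc}, \cite{Pe}). Since everything depends on it, we include a short proof.

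\begin{lemma}
\label{aut}
Let $A$ be an Artinian complete intersection of length $d$. Then:
\begin{enumerate}
\item $\dim(\Aut(A))\leq\tau$.
\item The identity component $\Aut(A)^0$ is solvable.
\end{enumerate}
\end{lemma}

\textbf{Proof.}
The group $\Aut(A)^0$ is the product of the corresponding groups of the local factors of $A$.
\par
1) Consider a local factor, of length $l$, embedding dimension $e$ and maximal ideal $\mm$. It is defined by $e$ equations of order at least two, so $l\geq 2^e$. An automorphism is determined by the images of $e$ generators, and these images lie in $\mm$. So the automorphism group has dimension at most $e(l-1)\leq(l-1)\lfloor\log_2d\rfloor$. Now sum over the factors.
\par
2) We may assume $A$ local, of embedding dimension $e$. If $\Aut(A)^0$ is not solvable, $SL_2$ acts non-trivially on $A$. Let $V^*\subset\mm$ be an invariant complement of $\mm^2$. It generates $A$, so it is a non-trivial representation. Let $I$ be the kernel of $Sym(V^*)\to A$ and let $W^*\subset I$ be an invariant complement of $V^*.I$. Then $\dim(W)=\dim(V)=e$. We get an equivariant polynomial map $g:V\to W$, without constant or linear terms, such that the origin is isolated in $g^{-1}(0)$. Consequently, if $g$ maps a linear subspace $V'$ into a linear subspace $W'$, then $\dim(V')\leq\dim(W')$.
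\par
Let $v_k$ be the multiplicity of the weight $k$ in $V$, let $V_{\geq k}$ be the sum of the weight spaces of weight at least $k$, and let $v_{\geq k}$ be its dimension; similarly for $W$. Since $g$ has order at least two, $g(V_{\geq k})\subset W_{\geq 2k}$ for $k\geq 0$. Moreover $g$ maps the vectors fixed by a maximal unipotent subgroup to vectors with the same property. These form subspaces of dimensions $v_0+v_1$ and $w_0+w_1$. Therefore:
$$
v_{\geq 0}\leq w_{\geq 0},\qquad v_{\geq 1}\leq w_{\geq 2},\qquad v_{\geq 2}\leq w_{\geq 4},\qquad v_0+v_1\leq w_0+w_1.
$$
By symmetry of the weights, the sum of the first two inequalities is $e\leq e-w_1$. So $w_1=0$, both are equalities, and taking their difference we get $v_0=w_0$. The fourth inequality now gives $v_1=0$. Hence $w_{\geq 2}=v_{\geq 1}=v_{\geq 2}\leq w_{\geq 4}$, and $w_2=0$. A representation of $SL_2$ with $w_1=w_2=0$ is trivial. Then $v_{\geq 1}=w_{\geq 2}=0$ and $V$ is trivial too, contradiction. \epf

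\subsection{The most special fibre occurs in codimension at most $\tau$.}

\begin{proposition}
\label{stratum}
With notations as in \ref{not}, there exist a fibre $A$ of $E$, a closed subvariety $Z\subset Y$ with $\dim(Z)\geq n-\tau$, and a principal bundle $P\to Z$ with group $\Gamma=\Aut(A)^0$, such that $E_{|Z}\simeq P\times^\Gamma A$ as bundles of algebras.
\end{proposition}

\textbf{Proof.}
Consider the affine scheme of commutative algebra structures with unit on the vector space $\C^d$ (see \cite{Po}), and let $B$ be the open subscheme of complete intersections. The group $GL_d$ acts on $B$. Its orbits are the isomorphism classes and its stabilizers are the automorphism groups.
\par
The scheme $B$ is smooth. Indeed a flat deformation of $\C[[y_1,\dots,y_e]]/(g_1,\dots,g_e)$ over a local Artinian ring is again given by $e$ equations, and any lifting of these equations to a larger Artinian ring gives a flat deformation; a basis lifts as well. Moreover the general fibre of the finite germ $(g_1,\dots,g_e):(\C^e,0)\to(\C^e,0)$ is reduced, so the orbit of the reduced algebra is dense in $B$. Its stabilizer is finite, hence $B$ has pure dimension $d^2$. It follows that the orbit of any $A\in B$ has codimension $\dim(\Aut(A))$, which is at most $\tau$ by Lemma \ref{aut}.
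\par
Let $\pi:Fr\to Y$ be the frame bundle of $E$. The multiplication of $E$ defines an equivariant morphism $\varphi:Fr\to B$. Among the orbits meeting the image of $\varphi$, choose one of minimal dimension, $O=GL_d.A$. The boundary of $O$ consists of orbits of smaller dimension, so $\varphi^{-1}(O)=\varphi^{-1}(\overline O)$ is closed. It is non-empty and, since $B$ is smooth, its components have codimension at most $\tau$. Being invariant, it is the inverse image under $\pi$ of a closed subset of $Y$. Let $Z$ be an irreducible component of this subset, with its reduced structure. Then $\dim(Z)\geq n-\tau$, hence
\begin{equation}
2\dim(Z)\geq N+2. \label{eq:Z}
\end{equation}
Since $\pi^{-1}(Z)$ is reduced, $\varphi$ induces an equivariant morphism $\pi^{-1}(Z)\to O\simeq GL_d/\Aut(A)$. The fibre of this morphism over $A$ is a principal $\Aut(A)$-bundle $P'\to Z$, whose associated bundle of algebras is $E_{|Z}$. The covering $P'/\Gamma\to Z$ is finite and \'etale. By (B) it has a section, and this section reduces $P'$ to a principal $\Gamma$-bundle. \epf

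\begin{corollary}
\label{filt}
With notations as in \ref{not}, $E$ has a filtration by subbundles $\oc_Y=F_0\subset F_1\subset\dots$, with $F_w=E$ for large $w$ and $F_v.F_w\subset F_{v+w}$, such that
$$
\gr_F(E)\simeq\bigoplus_{w\geq 0}\bar A_w\otimes\oc_Y(-w)
$$
as algebras, where $\bar A=\bigoplus\bar A_w$ is a graded $\C$-algebra with $\bar A_0=\C$.
\end{corollary}

\textbf{Proof.}
By Lemma \ref{aut} and the Lie-Kolchin theorem, $\Gamma$ fixes a complete flag in $A$. So $E_{|Z}$ has a flag. By (\ref{eq:Z}) and Prop. \ref{flag}, $E$ has a flag $(E_i)$ with quotients $\oc_Y(a_i)$, $a_1\geq\dots\geq a_d$.
\par
For an integer $w$, let $F_w$ be the largest $E_i$ such that $a_i\geq -w$ (and $F_w=0$ if there is none). Since $H^1(\oc_Y)=0$, we have $F_w/F_{w-1}\simeq\bar A_w\otimes\oc_Y(-w)$ for some vector space $\bar A_w$. There is no non-zero morphism $\oc_Y(a)\to\oc_Y(b)$ if $a>b$, so the product $F_v\otimes F_w\to E/F_{v+w}$ vanishes. The induced products on the quotients are matrices of sections of $\oc_Y$, i.e. of constants, and they make $\bar A$ a graded algebra.
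\par
Finally $X$ is reduced and connected and $f^*\oc_Y(1)$ is ample, so $h^0(E(k))=0$ for $k<0$ and $h^0(E)=1$. Hence $F_{-1}=0$ and $F_0=\oc_Y$. \epf

\subsection{The most special fibre is graded.}

The algebra $\bar A$ is a degeneration of every fibre of $E$, and a degeneration of complete intersections need not be a complete intersection. The point is that along $Z$ the degeneration is trivial.

\begin{proposition}
\label{graded}
With notations as above, $\bar A\simeq A$. In particular $\bar A$ is a complete intersection.
\end{proposition}

\textbf{Proof.}
Write $\Gamma=T\ltimes U$, with $T$ a torus and $U$ unipotent. The characters of $\Gamma$, or of any closed subgroup containing $T$, are identified with those of $T$. A character $\chi$ gives a line bundle $P_\chi$ on $Z$, and by Lemma \ref{pic}:
$$
P_\chi\equiv-\lambda(\chi)H,
$$
where $\lambda$ is an additive function with rational values. For $w\in\Q$, let $A_w\subset A$ be the sum of the eigenspaces of $T$ whose character satisfies $\lambda(\chi)=w$. Since $T$ acts by automorphisms, $A=\bigoplus A_w$ is a grading of the algebra $A$.
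\par
Let $\Gamma^+\subset\Gamma$ be the stabilizer of the filtration $A_{\leq w}$. It contains $T$, and its Lie algebra contains every eigenvector of $T$ in $\Lie(\Gamma)$ whose character satisfies $\lambda\leq 0$. So the characters of $T$ in $\Lie(\Gamma)/\Lie(\Gamma^+)$ satisfy $\lambda>0$. We now pull back $P$ and $E$ to the normalization $\tilde Z$ of $Z$.
\par\noindent
$\underline{Claim:}$ On $\tilde Z$ the bundle $P$ reduces to $\Gamma^+$.
\par\noindent
Choose a chain $1=U_0\subset U_1\subset\dots\subset U_s=U$ of closed normal subgroups of $\Gamma$ with $U_i/U_{i-1}\simeq\mathbf{G}_a$, and set $\Gamma_i=\Gamma^+U_i$. Thus $\Gamma_0=\Gamma^+$ and $\Gamma_s=\Gamma$. Suppose $P$ has been reduced to a $\Gamma_i$-bundle $P_i$; we have to reduce it to $\Gamma_{i-1}$. The quotient $\Gamma_i/\Gamma_{i-1}$ is homogeneous under $U_i/U_{i-1}$, so it is a point or an affine line. In the first case there is nothing to prove. In the second, $\Gamma_i$ acts on the line by affine transformations, and the linear part of the action is the character $\chi$ of $T$ on $\Lie(\Gamma_i)/\Lie(\Gamma_{i-1})$. Hence $P_i/\Gamma_{i-1}$ is a torsor under the line bundle $P_\chi$. Since $\lambda(\chi)>0$, the dual of $P_\chi$ is ample, and $H^1(\tilde Z,P_\chi)=0$ by (E). So the torsor has a section, which is the required reduction. This proves the claim.
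\par
The reduction gives a filtration of $E_{\tilde Z}$ by subbundles $F'_w$, $w\in\Q$, such that each fibre is isomorphic, as a filtered algebra, to $(A,A_{\leq w})$. The group $\Gamma^+$ is connected and solvable. Therefore $F'_w$ has a flag with quotients numerically equivalent to $-vH$, $v\leq w$, and $E_{\tilde Z}/F'_w$ has one with $v>w$. The pull-back of $F_{\lfloor w\rfloor}$ has the same two properties. Hence each of these two subbundles maps to zero in the quotient by the other, and they coincide. Taking the fibre at a point $y\in Z$, we get $\bar A\simeq\gr_F(E(y))\simeq\bigoplus A_w=A$. \epf

\subsection{Conclusion.}

Putting the three steps together we obtain:

\begin{theorem}
\label{thm}
With notations as in \ref{not}, there exist a weighted homogeneous Artinian complete intersection
$$
A=\C[y_1,\dots,y_e]/(\bar g_1,\dots,\bar g_e),\qquad \deg(y_i)=w_i>0,\quad e\leq\log_2d,
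$$
and a multiplicative filtration of $f_*\oc_X$ by subbundles, whose associated graded algebra is $\bigoplus A_w\otimes\oc_Y(-w)$. The Tschirnhausen bundle of $f$ is ample, and $f$ is totally ramified over a subvariety of codimension at most $\tau$.
\end{theorem}

\textbf{Proof.}
The first assertion follows from Cor. \ref{filt} and Prop. \ref{graded}, taking a minimal homogeneous presentation of $\bar A$. The bundle $(E/\oc_Y)^*$ is then a successive extension of line bundles $\oc_Y(w)$ with $w>0$, so it is ample. Since $A$ is local, $f$ is totally ramified over the subvariety $Z$ of Prop. \ref{stratum}. \epf

\section{Coverings of complete intersections.}

If the filtration splits, the equations of $A$ lift to equations of $X$.

\begin{theorem}
\label{thm2}
With notations as in \ref{not}, assume $H^1(\oc_Y(k))=0$ for every $k$. Set $S=\bigoplus_kH^0(\oc_Y(k))$ and $R=\bigoplus_kH^0(X,f^*\oc_Y(k))$. Then $f_*\oc_X$ is a sum of line bundles and
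$$
R\simeq S[y_1,\dots,y_e]/(g_1,\dots,g_e),
$$
where the $g_j$ are weighted homogeneous liftings of the $\bar g_j$ of Theorem \ref{thm}. Thus $X$ is a complete intersection in the total space of $\oc_Y(w_1)\oplus\dots\oplus\oc_Y(w_e)$.
\end{theorem}

\textbf{Proof.}
The assumption on $Y$ splits the filtration of Cor. \ref{filt}. So $R$ is a free $S$-module, with a homogeneous basis $b_1,\dots,b_d$, and $F_w$ is generated by the $b_i$ of degree at most $w$. Write $b_ib_j=\sum c_{ij}^kb_k$, where $c_{ij}^k\in S$ has degree $\deg(b_i)+\deg(b_j)-\deg(b_k)$. The multiplication tables of $\bar A$ and of $R/S_+R$ are both obtained by keeping only the $c_{ij}^k$ of degree zero. Hence $R/S_+R\simeq\bar A$.
\par
Lift the generators $y_i$ to homogeneous elements of $R$. By the graded Nakayama lemma, $S[y_1,\dots,y_e]\to R$ is surjective; let $I$ be its kernel. Since $R$ is free over $S$, we have $I/S_+I\simeq(\bar g_1,\dots,\bar g_e)$. By Nakayama's lemma again, $I$ is generated by homogeneous liftings of the $\bar g_j$. \epf

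\begin{corollary}
\label{lef}
With notations as in \ref{not}, assume that $Y$ is a complete intersection, of any multidegree.
\begin{enumerate}
\item $X$ is a complete intersection in $\mathbf{P}(1^{N+1},w_1,\dots,w_e)$.
\item There exists a finite flat morphism $\tilde f:\tilde X\to\PN$ of degree $d$, with $\tilde X$ locally a complete intersection, such that $X\simeq\tilde X\times_{\PN}Y$ over $Y$.
\item If $X$ is smooth, it is simply connected and $f^*:H^i(Y,\Z)\to H^i(X,\Z)$ is an isomorphism for $i<n$.
\end{enumerate}
\end{corollary}

\textbf{Proof.}
1) Theorem \ref{thm2} applies, and $S=\C[x_0,\dots,x_N]/(h_1,\dots,h_{N-n})$. Lift the $g_j$ to weighted homogeneous polynomials $\tilde g_j\in\C[x,y]$. Then $R=\C[x,y]/(h,\tilde g)$, and the number of equations is the codimension.
\par
2) The elements $x_0,\dots,x_N,\tilde g_1,\dots,\tilde g_e$ form a homogeneous system of pa\-ra\-me\-ters of $\C[x,y]$, with quotient $A$. So they form a regular sequence, and $\tilde R=\C[x,y]/(\tilde g)$ is free of rank $d$ over $\C[x]$. Take $\tilde X=Proj(\tilde R)$. Over each chart $x_i\neq 0$ it is defined by $e$ equations in $\C^N\times\C^e$.
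\par
3) The cone $Spec(R)$ is a complete intersection of dimension $n+1$, smooth outside its vertex. By \cite{Hm}, its link is $(n-1)$-connected. This link is the circle bundle over $X$ associated to $f^*\oc_Y(-1)$. Hence $X$ is simply connected and, by the Gysin sequence, its integral cohomology in degrees less than $n$ has the powers of $f^*H$ as a basis. The same holds for $Y$ and $H$. \epf

\begin{example}
\label{ex}
The dimension has to grow at least linearly with $d$. A general projection of the Segre variety $\mathbf{P}^1\times\mathbf{P}^{n-1}$ onto $\Pn$ is a covering of degree $n$ with $b_2=2$, so Cor. \ref{lef} fails for it if $n\geq 3$. The Grassmannian of lines of $\mathbf{P}^4$ is a covering of degree $5$ of $\mathbf{P}^6$ for which $f_*\oc_X$ splits but $R$ is not a complete intersection.
\end{example}

\begin{remark}
\begin{enumerate}
\item If $df$ has corank at most $e_0$ at every point, with $X$ smooth and $e_0\geq 1$, the proof of Lemma \ref{aut} shows that $\tau$ may be replaced by $e_0(d-1)$ throughout. We don't know whether the logarithm can always be removed.
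\item For a complete intersection $Y$ of codimension $c$ our assumption reads $n\geq c+2\tau+2$. We don't know whether the term $c$ is necessary.
\end{enumerate}
\end{remark}

\end{document}
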